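\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\X}{{\mathfrak X}}
\newcommand{\st}{{\mathfrak s}}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\Box$\bigskip}

\title{MIRROR PERIODS AND STABILITY CONDITIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the periods of the mirror family are central charges of
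Bridgeland stability conditions on the category of B-branes of any pair of
dual reflexive Gorenstein cones. These stability conditions form a
holomorphic family over an open subset of the K\"ahler moduli space near each
of its limit points, geometric or not.
\end{abstract}

\section{Introduction}

Batyrev and Borisov proved that Calabi-Yau complete intersections attached to
dual reflexive Gorenstein cones $C$ and $C^*$ have mirror string-theoretic
Hodge numbers \cite{BB}. Their formula involves only the two cones. They
expected it to describe an abelian gauge theory, which exists even if the
cones define no Calabi-Yau variety. The equality of Hodge numbers says in
particular that the K\"ahler moduli of such a theory and the complex moduli
of its mirror have the same dimension. The work of Douglas \cite{Do} and
Bridgeland \cite{Br,Br2} predicts much more:
\bigskip

{\em Each nondegenerate member of the mirror family defines a stability
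condition on the category of B-branes, up to autoequivalences. Its central
charge is given by the periods of that member.}
\bigskip

We prove this near every limit point of the mirror family, for all pairs
$(C,C^*)$.

Let $C\subset\overline M_{\bf R}$ and $C^*\subset\overline N_{\bf R}$ have
index $r$, degree elements $n_C$, $m_{C^*}$ and supporting polyhedra
$\Delta(C)$, $\Delta(C^*)$. Choose lattice points
$n_1,\ldots,n_p\in\Delta(C^*)$ which include the vertices, and a regular
triangulation $\Sigma$ of $\Delta(C^*)$ with vertices among them. We regard
simplices as subsets of $\{1,\ldots,p\}$ and put
$$U=\{x\in{\bf C}^p:\{i:x_i=0\}\in\Sigma\},$$
$$\widehat G=\Big\{\lambda\in({\bf C}^*)^p:\prod\lambda_i^{\langle m,n_i\rangle}=1
\mbox{ for all $m\in\overline M$ with }\langle m,n_C\rangle=0\Big\}.$$
The stack $\X=[U/\widehat G]$ has line bundles $\cO(a)$, $a\in{\bf Z}^p$, and
$x_i$ is a section of $\cO(e_i)$. A nonzero polynomial
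$$W=\sum_{m\in\Delta(C)\cap\overline M}c_m\prod x_i^{\langle m,n_i\rangle}$$
is a section of a line bundle $\chi$. Let $\X_W$ be its zero locus. The
{\em category of B-branes} is
$$\cD(W,\Sigma)=D^b(\X_W)/{\rm Perf}(\X_W),$$
the category of equivariant matrix factorizations of $W$. Up to equivalence
it does not depend on $\Sigma$ \cite{BL,BFK}.

The mirror family is defined by $f_u=\sum e^{u_i}z^{n_i}$, $u\in{\bf C}^p$.
Consider
$$\Phi(u)=\int_{\overline M_{\bf R}}
\exp\Big(\langle y,n_C\rangle-\sum_i e^{u_i+\langle y,n_i\rangle}\Big)\,dy.$$
Integration along $m_{C^*}$ turns $\Phi$ into a period of the form
$z^{n_C}f_u^{-r}\,d\log z$, whose residue is the Calabi-Yau form of the
mirror. After analytic continuation (Section 5) the rule
$$Z_u(\cO(a))=\Phi(u-2\pi\ii a)$$
defines a homomorphism $K_0(\X)\to{\bf C}$. We apply it to objects on $\X_W$
by pushing them forward. This is the central charge predicted by mirror
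symmetry, with all instanton corrections; compare \cite{Ho,Ir,HR}.

\begin{theo}\label{main}
Let $\omega\in{\bf Q}^p$ be a system of heights whose lower convex hull
induces $\Sigma$, chosen outside a finite union of hyperplanes. Let
$B\subset{\bf R}^p$ be open and bounded. For $t_0\gg0$ there is a holomorphic
map
$$\{u\in{\bf C}^p:{\rm Re}\,u\in B-t\omega\mbox{ for some }t>t_0\}
\longrightarrow{\rm Stab}(\cD(W,\Sigma)),\qquad u\mapsto\st_u,$$
such that $\st_u$ has central charge $Z_u$ and
$\cO(a)\otimes\st_{u-2\pi\ii a}=\st_u$.
\end{theo}

The main difficulty is that $\Sigma$ need not correspond to a variety or to a
Landau-Ginzburg orbifold. In general the limit is a hybrid one, in which
masses of branes have several exponentially different sizes \cite{AsP}. We do
not prove that the family extends over the whole moduli space, or that the
families for different $\Sigma$ continue one another.

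Stability conditions on smooth projective varieties were constructed by
C.~Li \cite{Li}; see also \cite{L7}. We use these results for projective
space. Stability conditions with prescribed classical central charges at
large volume are known on Calabi-Yau threefolds \cite{OA}. The Gepner point
conjectured by Toda \cite{To} was constructed for the quintic in \cite{OA}
and for all smooth projective hypersurfaces in \cite{ALT}. Z.~Li \cite{ZL}
treats twisted varieties by correcting a slicing whose phases are only
approximately right. Proposition \ref{straight} and Section 3 rest on the
same idea.
\bigskip

In Section 2 we give two general constructions of stability conditions,
modelled on Bridgeland's deformation theorem and on Langton's algorithm
\cite{La,AP}.

In Section 3 we treat projective toric stacks at large volume.

In Section 4 we pass to graded sums of line bundles over them, one coordinate
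at a time. The estimate used there was suggested by the spectral networks of
\cite{HKS}.

In Section 5 we stratify $\X$ and find the leading term of $Z_u$ on each
stratum.

In Section 6 we glue the strata in the manner of \cite{BBD} and prove Theorem
\ref{main}.

\section{Slicings and central charges}

We use the language of \cite{Br}. The {\em phase} of a complex number is its
argument divided by $\pi$. A stability condition $(Z,\cP)$ always has the
support property: $Z$ factors through a homomorphism $v$ to a lattice of
finite rank, and $\|v(E)\|\le{\rm const}\,|Z(E)|$ for semistable $E$. We write
$m(E)$ for the mass and $\phi^\pm(E)$ for the extreme phases. The distance
$\dist(\cP,\cQ)$ is the least $\delta$ with
$\cP(\phi)\subset\cQ[\phi-\delta,\phi+\delta]$ for all $\phi$. It is
symmetric. We abbreviate this interval to $[\phi\pm\delta]$.

\begin{rem}\label{facts}
{\rm We use the following facts.

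(a) If $A\to E\to B$ is a triangle in $\cP(I)$ and $I$ has length $<1$, then
$\phi^+(A)\le\phi^+(E)$ and $\phi^-(B)\ge\phi^-(E)$ \cite[Lemma 3.4]{Br}.

(b) The mass is subadditive in triangles \cite{Ik}.

(c) If $E\in\cP[\phi\pm h]$ and $h<1/2$, then
${\rm Re}\,e^{-\pi\ii\phi}Z(E)\ge\cos(\pi h)\,m(E)$.

(d) Let $H_\psi$ be the cohomology functor with values in $\cP(\psi,\psi+1]$.
Then $m_\psi(E)={\rm Im}\,e^{-\pi\ii\psi}Z(H_\psi E)$ is subadditive in
triangles. The total mass of the Harder-Narasimhan factors with phases in a
bounded interval is at most the sum of the $m_\psi(E)$ over
$\psi\in\frac12{\bf Z}$ in a slightly larger interval.}
\end{rem}

\begin{prop}\label{compare}
Let $(Z,\cP)$, $(Z',\cP')$ be stability conditions with
$\dist(\cP,\cP')\le1-c$, where $0<c\le1/2$. Let $0\le\delta<c$. If
$|Z-Z'|\le\sin(\pi\delta)|Z'|$ on $\cP'$-semistable objects, then
$\dist(\cP,\cP')\le\delta$.
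\end{prop}

\proof Let $E\in\cP(\phi)$ and let $A\to E\to B$ split off its first
$\cP'$-factor, of phase $\psi>\phi$. Since $B[-1]\in\cP(\le\psi-c)$, we have
$A\in\cP[\psi-1+c,\max(\phi,\psi-c)]$. The phase of $Z(A)$ is within $\delta$
of $\psi$, so $\psi\le\phi+\delta$. The last factor is treated dually. \qed

\begin{prop}\label{detect}
Let $R_a$ be exact functors between categories with slicings which do not
vanish simultaneously on any nonzero object. Assume
$R_a\cP(\phi)\subset\cP_a[\phi\pm h]$ with $h<1/2$. If
$R_aE\in\cP_a[\phi_1,\phi_2]$ for all $a$, then $E\in\cP[\phi_1-h,\phi_2+h]$.
\end{prop}

\proof Let $A\to E\to B$ split off the first factor, of phase
$\phi>\phi_2+h$. Then $R_aA\to R_aE$ is zero, so $R_aA[1]$ is a summand of
$R_aB$. Its phases are both $\ge\phi+1-h$ and $<\phi+h$. Hence all $R_aA$
vanish, a contradiction. The lower bound is dual. \qed

\begin{prop}\label{straight}
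Let $\cQ$ be a slicing, let $Z$ factor through $v$, and let
$0<\delta\le1/20$. Assume that for nonzero $E\in\cQ(\phi)$ the number $Z(E)$
is nonzero, has phase in $[\phi\pm\delta]$, and satisfies
$\|v(E)\|\le{\rm const}\,|Z(E)|$. Then there is a unique stability condition
$(Z,\cP)$ with $\dist(\cP,\cQ)\le\delta$.
\end{prop}

\proof Uniqueness follows from \ref{compare}. Let $I$ be a closed interval of
length $\le6\delta$. For nonzero $E\in\cQ(I)$ let $\psi(E)$ be the phase of
$Z(E)$ near $I$. Call $E$ {\em $I$-semistable} if $\psi(A)\le\psi(E)$ for all
triangles $A\to E\to B$ in $\cQ(I)$ with $A\ne0$. Looking at the extreme
$\cQ$-factors, we see that then $E\in\cQ[\psi(E)\pm\delta]$. Let $\cP(\psi)$
consist of $0$ and the $[\psi\pm\delta]$-semistable objects with
$\psi(E)=\psi$.

Let $E$ be $I$-semistable and $F$ be $I'$-semistable. Assume that
$\psi(E)>\psi(F)$ and that $J=[\psi(E)-\delta,\psi(F)+\delta]$ lies in
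$I\cap I'$. We claim that
\begin{equation}\label{van}
\Hom(E,F)=0.
\end{equation}
This is clear if $J$ is empty. Otherwise work in a heart of $\cQ$ centered at
a point of $J$. The image $P$ of a nonzero map lies in $\cQ(J)$. Let $K'$ be
the part of its kernel $K$ with phases $\ge\psi(E)-\delta$. Both $K'$ and
$E/K'$ lie in $\cQ(I)$. So $Z(K')$, like $Z(K/K')$, is zero or has phase in
$(\psi(E)-1,\psi(E)]$. Hence $\psi(P)\ge\psi(E)$. Dually $\psi(P)\le\psi(F)$,
which is absurd.

For given $E\in\cQ(I)$, only finitely many classes $v(A)$ occur in triangles
as above. Choose $A$ with maximal $\psi(A)$, and then with maximal $|Z(A)|$,
and repeat with $B$. This filters $E$ by $I$-semistable objects with
decreasing $\psi$.

Now let ${\cal V}_s$ consist of all $E\in\cQ(\le s+\delta)$ with
$\Hom(\cP(\psi),E)=0$ for $\psi>s$. Every object lies in some ${\cal V}_s$.
For $E\in{\cal V}_s$ put $I=[s\pm3\delta]$ and filter as above the truncation
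of $E$ in $\cQ(I)$. By \ref{facts}(a), its factors have $\psi\le s+2\delta$.
So those with $\psi>s-\delta$ belong to $\cP(\psi)$. The first of them maps
nontrivially to $E$, hence they all have $\psi\le s$. The cone $E'$ left after
removing them lies in ${\cal V}_{s-\delta}$ by (\ref{van}), and
$\phi^-_\cQ(E')\ge\phi^-_\cQ(E)$. After finitely many steps we reach $0$. This
gives Harder-Narasimhan filtrations. The support property is inherited from
$\cQ$. \qed

The next statement passes from a special fiber to a generic one. Let
$\rho:{\cal F}\to\cD$ be an exact functor of ${\bf C}$-linear triangulated
categories with right adjoint $\rho^!$. Let $\Psi$ denote autoequivalences of
both categories which commute with $\rho$. Assume:
\medskip

(L1) There are triangles $\Psi E\to E\to\rho^!\rho E$, with a natural first
map $z$, and $\Psi A[1]\to\rho\rho^!A\to A$.

(L2) ${\cal E}$ is a Verdier quotient of ${\cal F}$ in which
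$\Hom_{\cal E}(E,E')=\varinjlim_z\Hom_{\cal F}(\Psi^kE,E')$.

(L3) $\Hom_{\cal F}(E,\Psi^kE')=0$ for $k\gg0$.

(L4) For $A,B\in\cD$ and $k\gg0$, any $E$ with $\rho E\cong A\oplus\Psi^kB$
lies in a triangle $E'\to E\to E''$ with $\rho E'\cong A$ and
$\rho E''\cong\Psi^kB$.

\begin{prop}\label{langton}
Let $(Z,\cP)$ be a stability condition on $\cD$ such that $\Psi$ preserves
$v$ and each $\cP(\phi)$. Then ${\cal E}$ has a stability condition with
central charge $Z\circ\rho$, whose semistable objects of phase $\phi$ are
represented by the $E$ with $\rho E\in\cP(\phi)$. The phases of any $E$ in
${\cal E}$ lie between $\phi^-(\rho E)$ and $\phi^+(\rho E)$.
\end{prop}

\proof The first triangle in (L1), together with (L2) and (L3), gives
\begin{equation}\label{semicont}
\dim\Hom_{\cal E}(E,E')\le\sum_{k\in{\bf Z}}\dim\Hom(\Psi^k\rho E,\rho E').
\end{equation}
This proves the required vanishing of morphisms.

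Given $E_0$, consider the objects $E$ isomorphic to it in ${\cal E}$ such that
$\rho E$ has the class $v(\rho E_0)$, mass at most $m(\rho E_0)$, and phases
between $\phi^\pm(\rho E_0)$. Let $A\to\rho E\to B$ split off the first
factor. By the support property we can choose $E$ so as to minimize first the
phase $\phi$ of $A$ and then its mass. Let $E_1$ be the fiber of
$E\to\rho^!B$. The object $\rho^!B$ vanishes in ${\cal E}$, being a summand
of $\rho^!\rho\rho^!B$. There is a triangle $\Psi B\to\rho E_1\to A$, so $E_1$
is again one of our objects. The part of $\rho E_1$ of phase $\phi$ injects
into $A$. By minimality it equals $A$, whence $\rho E_1\cong A\oplus\Psi B$.
We repeat this $k\gg0$ times and apply (L4). Induction on the mass now gives
a filtration of $E_0$ with decreasing phases.

It remains to see that $v\circ\rho$ vanishes on objects which are zero in
${\cal E}$. The factors of such an object are zero in ${\cal E}$ too. So let
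$\rho E\in\cP(\phi)$ and $z^k=0$ on $E$. The cone of $z^k$ is filtered by
objects $\rho^!\Psi^l\rho E$, which receive no maps from $\Psi^kE[1]$. But
$\Psi^kE[1]$ is a summand of this cone. Hence $E=0$. \qed

\section{Toric stacks at large volume}

From now on stability conditions depend on a parameter $t\to\infty$. An
object is {\em fixed} if it does not depend on $t$. The symbols $o$ and $O$
are uniform in all objects not declared fixed.

\begin{dfn}
{\rm Two such stability conditions are {\em close} if their slicings have
distance $o(1)$ and their central charges on any $E$ differ by $o(1)m(E)$.}
\end{dfn}

\begin{theo}\label{Li} {\rm \cite{Li,L7}}
There is a continuous family of stability conditions $(Z_a,\cP_a)$, $a>0$, on
$D^b({\bf P}^n)$ with $Z_a=-\int e^{-\ii aH}\ch$. Coherent sheaves have phases
in $[1-n,1]$, and $\dist(\cP_a,\cP_a\otimes\cO(1))\to0$ as $a\to\infty$. For
each $a$ one has $\dim\Hom(\cO,E)\le{\rm const}\cdot m(E)$.
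\end{theo}

Let $Y$ be a smooth projective toric Deligne-Mumford stack of dimension $f$,
possibly with a generic stabilizer. Let $\eta$ be a rational ample class. The
integral $\int_Y$ is taken over the untwisted sector. Put
$$Z_Y(E)=-\int_Ye^{-\ii t\eta/2\pi}\ch(E).$$
For $x\in H^*(Y,{\bf C})$ let $Z_Y(xE)$ be the same expression with
$x\ch(E)$ in place of $\ch(E)$.

\begin{prop}\label{kernel}
Fix an invertible $g\in H^*(Y,{\bf C})$. Consider a family of objects $E$
with numbers $\phi=\phi(E)$. Assume that $Z_Y(g\,\cH\otimes E)$ is nonzero of
phase $\phi+o(1)$ for each fixed vector bundle $\cH\ne0$. Then
$Z_Y(xE)=o(1)|Z_Y(E)|$ for each fixed $x$ of positive degree.
\end{prop}

\proof Let $L$ be a globally generated line bundle. The function
$P(k)=Z_Y(g\,L^k\otimes E)/Z_Y(gE)$ is a polynomial of degree $\le f$. Apply
the assumption to $\cO$, to $L^k$, and to the kernel of a surjection
$\cO^{f+1}\to L^k$. We find that $P(k)$ and $f+1-P(k)$ have phase $o(1)$.
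So $|P(k)|\le f+2$ on an arbitrarily long range of integers $k\ge0$ if $t$ is
large. Hence the nonconstant coefficients of $P$ are $o(1)$. The powers of
the classes $c_1(L)$ span $H^{>0}(Y)$. Thus $Z_Y(xgE)=o(1)|Z_Y(gE)|$ for all
$x$ of positive degree, and the claim follows. \qed

Choose a finite map $\nu:Y\to{\bf P}^n$ with $\nu^*H=\ell\eta$, and let
$t=2\pi\ell a$ with $a\in{\bf Z}$.

\begin{theo}\label{base}
For $t\gg0$ there is a stability condition $\st_Y$ on $D^b(Y)$ with central
charge $Z_Y$ and the following properties:

{\rm (i)} $Z_Y(xE)=o(1)m(E)$ for fixed $x$ of positive degree;

{\rm (ii)} $\st_Y$ is close to its twist by any fixed line bundle, and to
$\st_Y$ for the next value of $t$;

{\rm (iii)} fixed objects have phases $O(1)$ and mass at most $e^{o(t)}$;

{\rm (iv)} $\dim\Hom(A,E)\le e^{o(t)}m(E)$ for fixed $A$.
\end{theo}

\proof We begin with ${\bf P}^n$ and real $a$. A vector bundle $\cH$ has
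finite left and right resolutions by sums of line bundles. So
$\cH\otimes\cP_a(\phi)\subset\cP_a[\phi\pm o(1)]$. By \ref{kernel},
$\partial_aZ_a=o(1)|Z_a|$ on semistable objects. By \ref{compare} and
\ref{facts}(c), phases and logarithms of masses then vary with speed $o(1)$.
Together with \ref{Li}, this gives (i)--(iv) for ${\bf P}^n$.

Let $e$ be a common multiple of the orders of the stabilizers of $Y$. Let
$L_1,L_2,\ldots$ be finitely many generators of ${\rm Pic}(Y)$, and put
$$\cG=\bigotimes_i\big(\cO\oplus L_i\oplus\cdots\oplus L_i^{e-1}\big)^{\otimes(f+1)}.$$
The fibers of $\cG$ contain all characters of the stabilizers. So the twists
$\cG(k)$ generate all coherent sheaves, as do the twists of $\cG^\vee$. For a
vector bundle $\cH$ put $T_\cH E=\nu_*(\cH^\vee\otimes E)$, and let
$T=T_\cG$. The functor $T$ is exact and faithful on quasi-coherent sheaves
and detects coherence. The orbifold Chern character of $\cG$ vanishes on all
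twisted sectors. By Riemann-Roch \cite{Toe} we get $Z_a(TE)=Z_Y(gE)$ for a
fixed class $g$ with positive constant term.

The category $\cP_a(>\phi)$ generates a $t$-structure on
$D_{qc}({\bf P}^n)$. It extends the given one, and its heart is the
ind-completion of $\cP_a(\phi,\phi+1]$ \cite[Proposition 2.13]{AGH}. We keep
the same notation for it. The objects $\cG\otimes\nu^*A$ with
$A\in\cP_a(>\phi)$ generate a $t$-structure on $D_{qc}(Y)$ \cite{AJS}. Let
$E'\to E\to E''$ be its truncation triangle for $E\in D^b(Y)$. By adjunction,
$TE''\in\cP_a(\le\phi)$. Further,
$T(\cG\otimes\nu^*A)=\nu_*{\cal E}nd(\cG)\otimes A$, and the first factor has a
finite left resolution by line bundles. Hence $TE'\in\cP_a(>\phi-o(1))$.

Choose $\psi$ near $\phi-1/2$ with $\tan\pi\psi$ rational. The heart
$\cP_a(\psi,\psi+1]$ is noetherian \cite[Proposition 5.0.1]{AP}, hence closed
under subobjects in its ind-completion. With respect to this heart, $TE'$
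lies in degrees $\le0$, agrees with $TE$ in degrees $<0$, and has
$H_\psi(TE')\subset H_\psi(TE)$. So $TE'$ and $E'$ are bounded coherent. The
same triangle shows that $E'=0$ for $\phi\gg0$ and $E''=0$ for $\phi\ll0$.
Letting $\phi$ run through $a^{-1}{\bf Z}$, we obtain a slicing $\cQ$ of
$D^b(Y)$ with $T\cQ(\phi)\subset\cP_a[\phi\pm o(1)]$.

Ext groups between vector bundles vanish in degrees $>f$. So a fixed bundle
$\cH$ is a summand of a finite complex of sums of $\cG(k)$ in degrees $\le0$.
By duality it is also a summand of such a complex in degrees $\ge0$.
Therefore
\begin{equation}\label{TH}
T_\cH\cQ(\phi)\subset\cP_a[\phi\pm o(1)].
\end{equation}
Taking $\cG\otimes\cH^\vee$ in place of $\cH$, we see that \ref{kernel}
applies to the objects of $\cQ(\phi)$. Thus $Z_Y$ has phase $\phi+o(1)$ on
them, and it bounds $v=\ch$ by Poincar\'e duality. Now \ref{straight} gives
$\st_Y$ and (i). Property (ii) follows from (i), (\ref{TH}) and \ref{detect}.

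The functor $T$ carries the part of $E$ with phases in
$(\psi+\frac14,\psi+\frac34]$ to a subquotient of $H_\psi(TE)$. So
$m(E)=O(m(TE))$, and (iii) follows from \ref{detect} and the case of
${\bf P}^n$. In (iv) we may assume that $A=\cH$ is a bundle and that $E$ is
semistable. Then $\Hom(\cH,E)$ is a summand of
$\Hom(\cO,T_{\cG\otimes\cH}E)$. By (\ref{TH}) and (i), the last object has
mass $O(m(E))$. \qed

\section{Graded modules}

Fix an integer $d>0$ and put $\zeta=e^{2\pi\ii/d}$. Let $D^{gr}(Y)$ be the
derived category of graded coherent sheaves on $Y$. We write $A(-w)$ for $A$
placed in degree $w$. We give it the central charge $\zeta^{-w}Z_Y(A)$ and
lower its phases by $2w/d$. Our aim is to extend this stability condition to
modules over ${\rm Sym}(L_1\oplus\cdots\oplus L_k)$. At first each line bundle
gets its own grading.

Let ${\cal C}$ be the bounded derived category of multigraded coherent
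modules over such an algebra. Let $(Z,\cP)$ be a stability condition on it,
and let $L$ be a line bundle with
$$L^{\pm1}\cP(\phi)\subset\cP[\phi\pm\varepsilon],\qquad
|Z(L^{\pm1}A)-Z(A)|\le\varepsilon\,m(A).$$
We omit the sign $\otimes$. Let $\cM$ be the category obtained by adjoining
$L$ in degree $1$ of a new grading. For $E=\bigoplus E_a\in\cM$ put
$R_aE={\rm Cone}(LE_{a-1}\to E_a)$. For $A\in{\cal C}$ let $F_aA$ be the free
module on $A$ in degree $a$, and let $Q_aA={\rm Cone}(F_{a+1}LA\to F_aA)$.
Then
\begin{gather}
\Hom(F_aA,E)=\Hom(A,E_a),\qquad\Hom(E,Q_aA)=\Hom(R_aE,A),\label{adj}\\
\Hom(Q_aA,E)=\Hom(LA,R_{a+1}E[-1]).\notag
\end{gather}
Every $E$ has a filtration with factors $F_aR_aE$, in order of increasing
$a$. Put
$$Z_\theta(E)=\sum_ae^{-\pi\ii\theta a}Z(R_aE).$$

\begin{prop}\label{variable}
Let $\theta_0>0$ be rational. There is $h_0<1/2$ such that for all
$\varepsilon$ small enough in terms of $\theta_0$, the category $\cM$ has a
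stability condition $(Z_{\theta_0},\cP^+)$ with
$$F_a\cP(\phi+\theta_0a)\subset\cP^+(\phi),\qquad
R_a\cP^+(\phi)\subset\cP[\phi+\theta_0a\pm h_0].$$
\end{prop}

\proof {\em Step 1.} Let $\theta\ge1+2\varepsilon$. Give the objects of
$F_a\cP(\phi+\theta a)$ the phase $\phi$. The group $\Hom(F_aA,F_bB)$ is zero
for $a<b$ and equals $\Hom(A,L^{a-b}B)$ for $a\ge b$. So a nonzero morphism
between objects with $a\ne b$ raises the phase by more than $1$. Refine the
filtration of $E$ by the Harder-Narasimhan filtrations of the $R_aE$. Two
adjacent factors whose phases do not decrease form a direct sum and can be
exchanged. Thus we get a stability condition, with $h_0=0$.

{\em Step 2.} We may now assume $\theta_0\le1$. We decrease $\theta$ from
$1+2\varepsilon$ to $\theta_0$. Put $h=(1-\theta)/2$ and $b=\theta_0/100$, and
let $\varepsilon\ll b$. For a finite interval $J\subset{\bf Z}$ let $\cM_J$
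consist of the objects with $R_aE=0$ for $a\notin J$. Fix $J_0$. Call a system
of stability conditions with central charge $Z_\theta$ on the $\cM_J$,
$J\subset J_0$, {\em good} if
\medskip

(a) the inclusions preserve semistable objects and their phases, and
$F_a\cP(\phi+\theta a)$ consists of semistable objects of phase $\phi$;

(b) for $A\in\cP(\alpha+\theta a)$ the phases of $Q_aA$ lie in
$[\alpha+h\pm b]$.
\medskip

\noindent
The system of Step 1 is good. For a good system and $E\in\cM_J$ semistable of
phase $\phi$, formulas (\ref{adj}) give
\begin{equation}\label{stalk}
R_aE\in\cP[\phi+\theta a\pm(h+b+\varepsilon)].
\end{equation}
At the ends of $J$ one uses $F_a$ in place of the missing $Q$. Namely,
$R_aE=E_a$ for $a=\min J$, and $\Hom(E,F_aA)=\Hom(R_aE,A)$ for $a=\max J$.

By (\ref{stalk}) and \ref{facts}(c), $\sum m(R_aE)=O(m(E))$. So
\ref{straight} allows us to change $\theta$ by a step of length independent
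of $\theta$, moving the slicings by at most $\delta\ll b$. After the step,
(a) holds up to $3\delta$, (b) holds with $2b$ in place of $b$, and
(\ref{stalk}) holds with the bound $h+2b$. We show that the new system is
good.

{\em Step 3.} Let $J\subset J'$ and let $E\in\cM_J$ be semistable of phase
$\phi$. Its factors in $\cM_{J'}$ have phases in $[\phi\pm2\delta]$. Their
images under $R_a$ have phases in one interval of length $<1$. By
\ref{facts}(c), these images vanish for $a\notin J$. So the factors belong to
$\cM_J$, where they have phases in $[\phi\pm4\delta]$. By \ref{facts}(a), the
first factor has phase $\le\phi$ and the last has phase $\ge\phi$. Hence $E$
is semistable in $\cM_{J'}$. The assertion about $F_a$ follows from
uniqueness in \ref{straight}. This proves (a).

{\em Step 4.} For (b) we may take $a=0$ and $J=\{0,1\}$. Let $E$ be the first
factor of $Q_0A$, of phase $\phi$, and put $A'=R_0E$. It is nonzero by
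(\ref{adj}). The images of all factors under $R_0$ have phases in an interval
of length $2h+8b<1$, and likewise for $R_1$. By \ref{facts}(a),
$$A'\in\cP[\phi-h-2b,\alpha],\qquad R_1E\in\cP(\le\alpha+1+\varepsilon).$$
If $\theta\ge1-2\varepsilon$, this gives $\phi\le\alpha+3\varepsilon$, which
suffices. Let $\theta<1-2\varepsilon$. On $\cM_J$ we have
$\Hom(F_1B,E)=\Hom(B,E_1)$ and $\Hom(E,F_0B)=\Hom(E_1,LB)$. By (a),
\begin{equation}\label{third}
E_1\in\cP(\le\phi+\theta),\qquad L^{-1}E_1\in\cP(\ge\phi).
\end{equation}
Now write
$$Z_\theta(E)=\big(Z(A')-e^{-\pi\ii\theta}Z(LA')\big)+e^{-\pi\ii\theta}Z(E_1).$$
By (\ref{third}), the second term is zero or has phase in $(\phi-1,\phi]$.
The first term equals $(1-e^{-\pi\ii\theta})Z(A')(1+O(\varepsilon))$, and
$1-e^{-\pi\ii\theta}$ has phase $h$. So its phase lies between $\phi-3b$ and
$\alpha+h+O(\varepsilon)$. The sum has phase $\phi$. Hence
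$\phi\le\alpha+h+O(\varepsilon)$.

For the last factor $E$ put $A'=L^{-1}R_1E[-1]$. It is nonzero and lies in
$\cP(\ge\alpha-2\varepsilon)$, and $R_0E\in\cP(\ge\alpha)$. This suffices if
$\theta\ge1-2\varepsilon$. Otherwise we use
$$Z_\theta(E)=\big(Z(A')-e^{-\pi\ii\theta}Z(LA')\big)+Z(L^{-1}E_1).$$
The second term is zero or has phase in $[\phi,\phi+1)$. As before we get
$\phi\ge\alpha+h-O(\varepsilon)$. This proves (b).

After finitely many steps we reach $\theta_0$. By \ref{detect} and
\ref{compare}, a stability condition on $\cM_J$ is determined by
$Z_{\theta_0}$ and (\ref{stalk}). So the results for different $J_0$ agree
and define $\cP^+$. For the support property we use the classes $v(R_aE)$,
summed over $a$ with the same value of $e^{\pi\ii\theta_0a}$. \qed

Let $S={\rm Spec}_Y{\rm Sym}(L_1\oplus\cdots\oplus L_k)$, where $L_i$ has
degree $d_i>0$ in a single grading. Let $F:D^{gr}(Y)\to D^{gr}(S)$ be the
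pull-back, and let $R$ be the derived restriction to the zero section.

\begin{theo}\label{hybrid}
For $t\gg0$ there is a stability condition $\st_S$ on $D^{gr}(S)$ with
central charge $Z_S=Z_Y\circ R$ such that:

{\rm (i)} $F$ preserves semistability and phases, and the twist $(1)$
preserves semistability and raises phases by $2/d$;

{\rm (ii)} if $E$ is semistable of phase $\phi$, then $RE$ has phases
$\phi+O(1)$ and mass $O(m(E))$;

{\rm (iii)} properties \ref{base}{\rm (ii)} and {\rm (iii)} hold for $\st_S$,
with line bundles coming from $Y$.
\end{theo}

\proof Start from $D^{gr}(Y)$ and apply \ref{variable} with
$\theta_0=2d_i/d$ for $i=1,\ldots,k$. By \ref{detect} and \ref{compare},
close stability conditions on ${\cal C}$ give close ones on $\cM$, and equal
ones give equal ones. So the hypothesis of \ref{variable} holds at each step,
and all grading shifts act by translation of phases. This proves the theorem
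for modules graded by $\Lambda={\bf Z}^{1+k}$. The single grading is the map
$\deg:\Lambda\to{\bf Z}$, $(w,a)\mapsto w+\sum d_ia_i$.

Let $\gamma\in\Lambda$ be primitive with $\deg\gamma=0$. Apply \ref{langton}
to the derived category ${\cal F}$ of $\Lambda$-graded $\cO_S[z]$-modules,
where $z$ has multidegree $\gamma$. Here $\rho$ is the restriction to $z=0$
and $\Psi=(-\gamma)$. Inverting $z$ gives the category ${\cal E}$ of
$\Lambda/\gamma$-graded modules. Choose a linear function on $\Lambda$ which
is positive on $\gamma$ and on the multidegrees of the $L_i$. Every
$E\in{\cal F}$ is filtered by the free modules on the graded pieces of
$R\rho E$, ordered by this function. This gives (L3) and (L4). It also shows
that (ii) passes to ${\cal E}$. The other properties pass to ${\cal E}$ by
\ref{langton}. After $k$ such steps $\Lambda={\bf Z}$. \qed

\section{Periods of the mirror family}

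For a maximal simplex $\sigma\in\Sigma$ write $n_C=\sum_{i\in\sigma}q_in_i$,
and put $q_i=0$ for $i\notin\sigma$. Let $\tau=\tau^+\cup\tau^-$ be the set of
$i$ with $q_i\ne0$, divided by sign. It determines the $q_i$ and the number
$\mu=\sum q_i\omega_i$. Let $\tau_1,\ldots,\tau_s$ be the sets which occur.
Our assumption on $\omega$ is that their numbers $\mu_j$ are distinct. We
order them so that $\mu_1>\cdots>\mu_s$.

Choose $d$ so that all $dq_i$ are integers. Replace $\widehat G$ by
$\{(\lambda,\xi):\chi(\lambda)=\xi^d\}$, and write $(1)$ for the twist by
$\xi$. This replaces $D^b(\X)$ and $\cD(W,\Sigma)$ by sums of $d$ copies of
themselves. A stability condition on such a sum restricts to each summand.
We put $Z_u(E(1))=\zeta Z_u(E)$.

For $\tau=\tau_j$ the cocharacter $\xi\mapsto((\xi^{dq_i}),\xi)$ splits the
new group as $G\times{\bf C}^*$, where $G=\ker\chi$. The substack
$Y_j\subset[U/G]$ where $x_i=0$ for $i\in\tau$ is projective, because $n_C$ is
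interior to $C^*$. The class $\eta=\sum\omega_iD_i$, where
$D_i=c_1(\cO(e_i))$, is ample on it. The open substack of $\X$ given by the
star of $\tau$ is the graded total space
$$V_j={\rm Spec}_{Y_j}{\rm Sym}\Big(\bigoplus_{i\in\tau}L_i\Big),\qquad
L_i=\cO(-e_i),\quad\deg L_i=dq_i.$$
Let $S_j\subset V_j$ be defined by $x_i=0$ for $i\in\tau^-$. The $S_j$ are the
Bia\l ynicki-Birula strata of $\X$. The stratum containing the orbit of a
simplex $\sigma'$ has the largest value of $\mu$ among the maximal simplices
containing $\sigma'$. Hence $\X_j=S_1\cup\cdots\cup S_j$ is open, and
$\iota:S_j\to\X_j$ is the closed embedding defined by $x_i=0$, $i\in\tau^-$.
Theorem \ref{hybrid} applies to each $S_j$.

Let $\Phi_\beta$ be the integral $\Phi$ with a complex vector $\beta$ in place
of $n_C$. It is holomorphic for $|{\rm Im}\,u_i|<\pi/2$ and ${\rm Re}\,\beta$
interior to $C^*$. We recall its well-known expansion.

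\begin{prop}\label{series}
For generic $\beta$, and $-{\rm Re}\,u$ deep in the cone of heights inducing
$\Sigma$,
\begin{equation}\label{gkz}
\Phi_\beta(u)=\sum_\sigma\frac1{|\det\sigma|}\sum_{k_l\ge0\ (l\notin\sigma)}
\ \prod_{l\notin\sigma}\frac{(-e^{u_l})^{k_l}}{k_l!}
\prod_{i\in\sigma}\Gamma(y_i)e^{-y_iu_i},
\end{equation}
where $\sigma$ runs over maximal simplices and
$\beta+\sum k_ln_l=\sum_{i\in\sigma}y_in_i$.
\end{prop}

\proof Split each inner sum by the class of $\sum k_ln_l$ modulo the lattice
spanned by $\sigma$. The resulting series converge in the stated region,
locally uniformly in $\beta$ away from the poles. They form a basis of
solutions of the hypergeometric system satisfied by $\Phi_\beta$ \cite{GKZ}.
The coefficients of $\Phi_\beta$ in this basis are meromorphic in $\beta$.
Take ${\rm Re}\,\beta$ deep in the cone over $\sigma$, and expand the factors
of the integrand with $l\notin\sigma$ by Taylor's formula to a high order.
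Integration gives the terms of (\ref{gkz}) for $\sigma$ up to this order. The
remainder and the series for the other simplices are smaller as
$u\to\infty$ in the direction $-\omega$. So the coefficients for $\sigma$
equal $1$ on an open set of $\beta$, hence everywhere. \qed

Let $\beta=n_C+\epsilon\beta_0$ with $\beta_0$ generic and $\epsilon\ne0$
small. The right side of (\ref{gkz}) is defined for all ${\rm Im}\,u$. Its
negative Laurent coefficients in $\epsilon$ vanish for small ${\rm Im}\,u$,
hence identically. Its value at $\epsilon=0$ is the continuation of $\Phi$.
The terms for $\sigma$ are $2\pi\ii$-periodic in $u_l$ for $l\notin\sigma$.
So $\cO(a)\mapsto\Phi_\beta(u-2\pi\ii a)$ vanishes on the Koszul relations
coming from non-simplices. Adding $(\langle m,n_i\rangle)_i$ to $a$ multiplies
it by $e^{2\pi\ii\langle m,\beta\rangle}$. Thus $Z_u$ is well defined on
$K_0(\X)$ and invariant under $\chi$.

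\begin{prop}\label{asympt}
Let $E\in D^b(\X)$ be a fixed object whose restriction to $\X_j$ is
$\iota_*FA(-w)$ with $A\in D^b(Y_j)$. Let $u=u_0-t\omega$ with $u_0$ bounded.
Then for some $c>0$
$$Z_u(E)=\kappa_j(u)\big(\zeta^{-w}Z_{Y_j}(gA)+O(e^{-ct})\big).$$
Here $\kappa_j(u)$ is a nonzero constant times $\exp(-\sum q_iu_i)$, so that
$|\kappa_j|$ is of order $e^{t\mu_j}$. The class $g$ depends only on $j$ and
$u_0$, is bounded, and has constant term $1$.
\end{prop}

\proof The class of $E$ is a combination of line bundles on closed toric
strata outside $\X_{j-1}$. Lift them to classes equivariant for
$({\bf C}^*)^p$, and compute $Z_u(E)$ from (\ref{gkz}) by Cauchy's formula on
a small circle around $\epsilon=0$. The simplices with $\mu>\mu_j$ contribute
nothing. The simplices with $\mu<\mu_j$, and the terms with $k\ne0$, contribute
$O(e^{t(\mu_j-c)})$ if the circle is small enough.

The remaining terms depend only on the restriction to $\X_j$. They form the
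localization formula for an equivariant integral over $Y_j$. For
$\iota_*\cO(a)$ its value at $\epsilon=0$ is
$$\int_{Y_j}e^{\sum(2\pi\ii a_i-u_i)(q_i+D_i)}
\prod_{i\notin\tau}\Gamma(1+D_i)\prod_{i\in\tau^+}\Gamma(q_i+D_i)
\prod_{i\in\tau^-}\frac{2\pi\ii\,e^{-\pi\ii(q_i+D_i)}}{\Gamma(1-q_i-D_i)}.$$
The last factors are $(1-e^{-2\pi\ii y})\Gamma(y)$ at $y=q_i+D_i$. All three
products have nonzero constant terms. It remains to rescale each $D_i$ by
$1/2\pi\ii$. \qed

\section{Mirror periods as central charges}

Put $\cD_j=D^b(\X_j)$. Let $\cN\subset\cD_j$ consist of the objects supported
on $S_j$. Let $\cN_w\subset\cN$ consist of the objects $\iota_*FA(-w)$ with
$A\in D^b(Y_j)$.

\begin{prop}\label{sod}
There is a semiorthogonal decomposition of $\cD_j$ into the pieces
$\cD_{j,w}=\cD_{j,0}(-w)$, $w\in{\bf Z}$. One has
$\cD_{j,w}=\langle\cN_w,{\cal L}_w\rangle$, where $\cN_w\cong D^b(Y_j)$ and
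restriction identifies ${\cal L}_w$ with $\cD_{j-1,w}$.
\end{prop}

\proof By \cite{HL}, $\cN$ has a semiorthogonal decomposition into the
$\cN_w\cong D^b(Y_j)$. Moreover
$\cD_j=\langle\cN_{\ge w},{\cal W}_w,\cN_{<w}\rangle$ for each $w$, and
restriction is an equivalence ${\cal W}_w\to\cD_{j-1}$. We use induction on
$j$. Let ${\cal A}(w',w)$ be generated by $\cN_{<w}$ and the lift of
$\cD_{j-1,<w'}$ to ${\cal W}_w$. It is one half of a semiorthogonal
decomposition. It consists of the objects which restrict into $\cD_{j-1,<w'}$
and have no morphisms to $\cN_{\ge w}$. So we have a chain
$$\cdots\subset{\cal A}(w,w)\subset{\cal A}(w+1,w)\subset{\cal A}(w+1,w+1)\subset\cdots$$
whose successive complements are the lift ${\cal L}_w$ of $\cD_{j-1,w}$ and
$\cN_w$. Any object lies in ${\cal A}(w,w)$ for $w\gg0$ and is orthogonal to
it for $w\ll0$. \qed

Each $D^b(Y_j)$ has a full exceptional collection \cite{Ka}; a generic
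stabilizer only replaces this category by a finite sum of copies. So
$\cD_{j,0}$ has a full exceptional collection $\{P_\alpha\}$, compatible with
restriction. Every $E\in\cD_j$ has a canonical filtration with factors
$P_\alpha(-w)[k]$.

\begin{dfn}
{\rm We write $\|E\|$ for the number of these factors and call the numbers
$k-2w/d$ the {\em positions} of $E$. We define $Z_j$ on $K_0(\cD_j)$ by giving
$P_\alpha(-w)$ the value of $Z_u$ on the corresponding object of $D^b(\X)$.}
\end{dfn}

The function $\|E\|$ is subadditive in triangles. It bounds the class of $E$
in the lattice $K_0(\cD_j)/(\chi-1)$, which we take as $v$. From now on $t$
runs through an arithmetic progression suitable for all $Y_j$. The remainder
of $t$ is absorbed in $u_0$.

\begin{theo}\label{glue}
Let $u=u_0-t\omega$ with $u_0$ bounded and $t\gg0$. Then $\cD_j$ has a
stability condition with central charge $Z_j$ on which $(1)$ acts by raising
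phases by $2/d$. A semistable $E$ of phase $\phi$ has positions $\phi+O(1)$,
and
$$|Z_j(E)|\ge e^{t\mu_j-o(t)}\|E\|.$$
\end{theo}

\proof We use induction on $j$. Fix $\delta<1/(100s)$ with
$1/\delta\in d{\bf Z}$. Write $S$, $Y$, $V$ for $S_j$, $Y_j$, $V_j$, and $E|$
for the restriction to $\X_{j-1}$. We add to all phases on $S$ and $Y$ the
phase of $\kappa_j(u)$, chosen continuously in $u$. We do not rescale masses.
For $J\subset\tau^-$ put $L_J=\bigotimes_{i\in J}L_i$. By \ref{hybrid}, each
$L_i$ with $i\in\tau^-$ raises phases by $2|q_i|+o(1)$.

{\em Step 1. The categories $\cN(\phi)=\iota_*\cP_S(\phi)$ form a slicing of
$\cN$.} Morphisms vanish as required because
$\iota^*\iota_*A=\bigoplus_JL_JA[|J|]$. Let $\pi:V\to S$ be the projection and
let $N\in\cN$. The cone of $\pi_*N\to\iota^*N$ is filtered by the
$L_J\pi_*N[|J|]$ with $J\ne\emptyset$. So the map from $\pi_*N$ to its last
factor $A$ extends to $\iota^*N$. It gives a map $N\to\iota_*A$, and $\pi_*$
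of the fiber has one factor less. Induction proves the claim. We give $\cN$
the masses of $\st_S$.

Let $A\in D^b(Y)$ be semistable of phase $\phi$. Its multiplicities along the
exceptional collection are dimensions of $\Hom$ groups from shifts of fixed
objects. By \ref{base}(iii) and Serre duality, only shifts $\phi+O(1)$ occur.
By \ref{base}(iv) and \ref{hybrid}(ii), we conclude that
\begin{equation}\label{onN}
N\in\cN(\phi)\mbox{ has positions }\phi+O(1),\qquad\|N\|\le e^{o(t)}m(N).
\end{equation}
Put $Z'(E)=Z_j(E)-Z_{j-1}(E|)$. By \ref{asympt}, \ref{base}(i) and
(\ref{onN}),
\begin{equation}\label{charge}
|Z'(E)|\le e^{t\mu_j+o(t)}\|E\|,\qquad
Z'(N)=\kappa_j\big(Z_S(\pi_*N)+o(1)m(N)\big).
\end{equation}
For $j=1$ we have $\cD_1=\cN$, and \ref{straight} finishes the proof. Let
$j>1$.

{\em Step 2. Gluing of $t$-structures.} Let $K_k$ be the Koszul complex of
the $x_i^k$, $i\in\tau^-$. Then $\iota^*K_k=\bigoplus_JL_J^k[|J|]$. The
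summands with $J\ne\emptyset$ raise phases by an amount which tends to
infinity with $k$. So for given $E$ and $\phi$, and for $k\gg0$, the map
$E\to EK_k$ is bijective on morphisms to $\cN(\le\phi+1)$. Truncating $EK_k$,
we get a map from $E$ to an object of $\cN(\le\phi)$ whose fiber has no
morphisms to $\cN(\le\phi)$. Dually, $EK_k^\vee$ gives a map from an object of
$\cN(>\phi)$ whose cone has no morphisms from $\cN(>\phi)$. Put
\begin{align*}
\cD^{>\phi}&=\{E:\ \phi^-(E|)>\phi,\ \Hom(E,\cN(\le\phi))=0\},\\
\cD^{\le\phi}&=\{E:\ \phi^+(E|)\le\phi,\ \Hom(\cN(>\phi),E)=0\}.
\end{align*}
A morphism from the first category to the second vanishes on $\X_{j-1}$. So
it factors through $\cN$, and therefore it is zero. To truncate $E$, lift the
truncation triangle of $E|$ to a triangle $E'\to E\to E''$. Then correct first
$E''$ and next $E'$ by the two maps just constructed. We obtain bounded
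$t$-structures and a slicing
$$\cQ(\phi)=\cD^{>\phi-\delta}\cap\cD^{\le\phi},\qquad\phi\in\delta{\bf Z}.$$
Note that $\Hom(E,\cN(\le\phi))=0$ implies $EK_k\in\cN(>\phi)$ for all $k$,
since $K_k^\vee$ does not raise phases. Dually, $\Hom(\cN(>\phi),E)=0$ implies
$EK_k^\vee\in\cN(\le\phi)$.

{\em Step 3. If $E\in\cQ(\phi)$, then $E$ has positions $\phi+O(1)$, and}
\begin{equation}\label{size}
\|E\|\le e^{o(t)}\big(m(\iota^*E)+\|E|\|\big).
\end{equation}
The last remark with $k=1$ shows that $\iota^*E$ has phases $\phi+O(1)$. By
\ref{sod}, $E$ has a filtration with factors of two kinds. There are
$\|E|\|$ objects $P=P_\alpha(-w)[k]$ lifted from $\X_{j-1}$; by induction they
have positions $\phi+O(1)$. There is also one object $N_w=\iota_*FA_w(-w)$ for
each $w$.

Let $S^-\subset V$ be defined by $x_i=0$ for $i\in\tau^+$. Let $\Lambda_w(E)$
be the part of degree $w$ of the direct image of $E|_{S^-}$ on $Y$. Let
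$\Lambda_w^!(E)$ be the same with supports in $Y$. These are exact functors to
$D^{gr}(Y)$. Their values are filtered by graded pieces of
$$L^aR\iota^*E\quad(a_i\ge0)\qquad\mbox{and}\qquad
L^{-a}R\iota^*E[-|\tau^-|]\quad(a_i\ge1)$$
respectively, where $a\in{\bf Z}^{\tau^-}$. Both send $N_w$ to $A_w(-w)$ and
kill $N_{w'}$ for $w'\ne w$. So $A_w(-w)$ is an iterated extension of
$\Lambda_w(E)$ and of objects $\Lambda_w(P)[\pm1]$. This bounds its phases
from below by $\phi-O(1)$. The same argument with $\Lambda^!_w$ bounds them
from above by $\phi+O(1)$. We can therefore estimate $\sum m(A_w)$ by
\ref{facts}(d), using $\Lambda_w$. Only boundedly many $a$ contribute. The
objects $P$ are fixed up to twist and shift, so each contributes at most
$e^{o(t)}$. By \ref{hybrid}(ii), $E$ contributes $O(m(\iota^*E))$. Now
(\ref{onN}) gives the claim.

{\em Step 4. If moreover $\Hom(E,\cN(\le\phi+\delta))=0$, then
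$\|E\|\le e^{o(t)}\|E|\|$.} Let the phases of $\iota^*E$ be at most $\phi+c$,
where $c=O(1)$. Let $\widetilde K_k$ be the cone of $K_k^\vee\to\cO\to K_k$.
Then
$$\iota^*\widetilde K_k=\bigoplus_{J\ne\emptyset}
\big(L_J^k[|J|]\oplus L_J^{-k}[1-|J|]\big).$$
By Step 3 we can choose $k$, independent of $E$ and $t$, so that no
$N_w\widetilde K_k$ has a phase in $[\phi,\phi+c+4]$. Let
$\phi\le\psi\le\phi+c+3$. Then only the factors $P$ contribute to
$m_\psi(E\widetilde K_k)$. Since $H_\psi(EK_k^\vee)=0$, the object
$H_\psi(EK_k)$ embeds in $H_\psi(E\widetilde K_k)$. Hence
$$m_\psi(EK_k)\le m_\psi(E\widetilde K_k)\le e^{o(t)}\|E|\|.$$
All phases of $EK_k$ exceed $\phi+\delta$, and $\delta$ is fixed. So its
factors of phase at most $\phi+c+2$ have total mass at most
$e^{o(t)}\|E|\|$. Finally, $\iota^*E$ is a summand of $\iota^*(EK_k)$, and
$\iota^*$ does not lower phases on $\cN$. By \ref{facts}(d) we get
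$m(\iota^*E)\le e^{o(t)}\|E|\|$. It remains to apply (\ref{size}).

{\em Step 5.} Let $E\in\cQ(\phi)$. Step 2 gives a triangle $E'\to E\to N$
with $N\in\cN[\phi\pm\delta]$ and with $E'$ as in Step 4. We have
$$Z_j(E)=Z_{j-1}(E|)+Z'(N)+Z'(E').$$
The first two terms, if nonzero, have phases within $\delta+o(1)$ of $\phi$.
The first has absolute value at least $e^{t\mu_{j-1}-o(t)}\|E|\|$. By
(\ref{charge}) and Step 4, the third is at most $e^{t\mu_j+o(t)}\|E|\|$. It is
negligible because $\mu_j<\mu_{j-1}$. So $Z_j(E)$ has phase in
$[\phi\pm2\delta]$. By (\ref{onN}) its absolute value is at least
$e^{t\mu_j-o(t)}\|E\|$. Now \ref{straight} gives the stability condition. Its
uniqueness gives the statement about the twist $(1)$. \qed

\noindent
{\em Proof of Theorem \ref{main}.} For $j=s$ we have a stability condition on
$D^b(\X)$ with central charge $Z_u$. We first check how it depends on $u$.
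Suppose that the slicings of $\cD_{j-1}$ and $\cN$ move by at most
$\varepsilon$. Then the categories $\cD^{>\phi}$ move by at most
$\varepsilon$, and the slicing of $\cD_j$ by at most $\varepsilon+5\delta$.
By \ref{hybrid}(iii), a bounded change of $t$ moves $\st_S$ by $o(1)$. So the
slicings obtained for nearby $u$ have distance less than $1/2$, however $u$ is
written as $u_0-t\omega$. By \ref{straight} and \ref{compare}, they are the
deformations of one another. Thus the family is well defined and continuous.
It is holomorphic because $Z_u$ is.

Tensoring by $\cO(a)$ raises phases on $S_j$ by $2\sum q_ia_i+o(1)$. Up to the
error, this is the change of the phase of $\kappa_j$ under
$u\mapsto u-2\pi\ii a$. Since $Z_{u-2\pi\ii a}(E)=Z_u(E\otimes\cO(a))$, the
same argument proves the equivariance for bounded $a$ and ${\rm Im}\,u$. This
equivariance extends the family to all ${\rm Im}\,u$.

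It remains to introduce $W$. Apply \ref{langton} with ${\cal F}=D^b(\X_W)$,
with $\rho$ the direct image to $\X$, and with $\Psi=(d)[-2]$. The functor
$\Psi$ preserves phases and $v$. The triangles (L1) are the usual ones for a
Cartier divisor. The cones of $z$ are perfect, and $\Hom(\Psi^kP,E)=0$ for $P$
perfect and $k\gg0$. So (L2) holds for ${\cal E}=\cD(W,\Sigma)$. Property (L3)
holds because complexes are bounded, and (L4) is given by the standard
truncation. We obtain $\st_u$. Continuity and equivariance follow from the
description of semistable objects and phases in \ref{langton}. \qed

\begin{coro}
Let $\widehat V$ be a generic Calabi-Yau complete intersection of any
dimension, defined by a nef-partition in a projective crepant toric
Deligne-Mumford resolution of a Gorenstein toric Fano variety. On an open set
near the large volume limit, the periods $Z_u$ of the mirror are central
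charges of stability conditions on $D^b(\widehat V)$.
\end{coro}

\proof For the corresponding $\Sigma$ one has
$D^b(\widehat V)\cong\cD(W,\Sigma)$ \cite{BL}. \qed

The following inequality is the mass-Hom bound, which is used in \cite{HLR}
to construct proper moduli spaces of semistable objects.

\begin{coro}
Assume that $\cD(W,\Sigma)$ is smooth and proper. For each $\st_u$ and each
object $A$ there is a constant $c_A$ with $\dim\Hom(A,E)\le c_A\,m(E)$ for
all $E$.
\end{coro}

\proof We may assume that $\rho E$ is semistable of phase $\phi$. By Serre
duality, $\Hom(A,E)$ vanishes unless $\phi$ lies in a bounded interval. Then,
by \ref{glue}, $\rho E$ is filtered by at most ${\rm const}\cdot m(E)$ objects,
taken from a finite set up to powers of $\Psi$. Morphism spaces on $\X$ are
finite-dimensional, since $[U/G]$ is proper over a positively graded affine
cone. The claim now follows from (\ref{semicont}). \qed

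\end{document}
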